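\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{exm}[theorem]{Example}
\newenvironment{definition}{\begin{dfn}\rm}{\end{dfn}}
\newenvironment{remark}{\begin{rmk}\rm}{\end{rmk}}
\newenvironment{example}{\begin{exm}\rm}{\end{exm}}
\newenvironment{proof}{\begin{trivlist}\item[]{\em Proof: }}{\hfill$\Box$\end{trivlist}}

\newcommand{\ca}{{\cal A}}
\newcommand{\cb}{{\cal B}}
\newcommand{\cc}{{\cal C}}
\newcommand{\cd}{{\cal D}}
\newcommand{\cg}{{\cal G}}
\newcommand{\ch}{{\cal H}}
\newcommand{\cm}{{\cal M}}
\newcommand{\cn}{{\cal N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
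\newcommand{\wdim}{\operatorname{wd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Higher Amenability for Operator Algebras:
\vspace{.15in}

Nuclearity and Simplicial Dimension}
\vspace{.25in}

Claude. Autonomous unpublished manuscript
\end{center}
\vspace{.2in}

\begin{abstract}
A $C^*$-algebra whose Hochschild cohomology with dual coefficients vanishes in
a single positive degree is shown to be nuclear, and the corresponding
condition on a von Neumann algebra is shown to imply injectivity. For the
non-self-adjoint algebra of an open subsemigroupoid of an \'etale groupoid,
such vanishing occurs exactly when the diagonal is nuclear and strings of
non-invertible arrows have bounded length. For a regular limit algebra this
means that there is a presentation whose reduced simplicial complexes have
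bounded dimension. The method gives nonzero cohomology in every degree for the
disc algebra, for infinite nests, and for all non-amenable discrete groups.
\end{abstract}

\newpage

The Hochschild cohomology of a digraph algebra is a simplicial matter. With
coefficients in the algebra it is the cohomology of the complex of the digraph,
and with any coefficients it vanishes above the dimension of the reduced
complex. Power \cite{pow2} carried the simplicial side of this picture to
infinite-dimensional operator algebras by means of stable homology, and
proposed that the resulting groups are more tractable than those of Banach
algebra cohomology. This raises the question of what happens on the other side.
For which operator algebras does Hochschild cohomology remain a theory of
finite dimension, as it would if it were governed by a finite-dimensional
complex? We answer this question, with dual coefficients, for all
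$C^*$-algebras and von Neumann algebras, and for the non-self-adjoint algebras
which are coordinatised by \'etale groupoids.

A Banach algebra $\ca$ is {\em $n$-amenable} if $H^n(\ca,X)=0$ for every dual
Banach bimodule $X$. For $n=1$ this is Johnson's amenability \cite{joh}, and
Connes \cite{con2} proved that amenable $C^*$-algebras are nuclear. The
conditions become weaker as $n$ increases, and digraph algebras show that they
are all distinct. Our first main result, Theorem \ref{cstar}, is that Connes'
theorem nevertheless holds in every degree:
\begin{quote}
{\em a $C^*$-algebra which is $n$-amenable for some $n$ is nuclear.}
\end{quote}
The second, Theorem \ref{groupoid}, shows that for coordinatised
non-self-adjoint algebras there is exactly one further obstruction, namely the
existence of arbitrarily long chains in the underlying order. It follows that a
regular limit algebra is $n$-amenable for some $n$ precisely when it can be
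built from digraphs whose reduced complexes have bounded dimension. Thus the
triangular UHF algebras $\varinjlim T_{n_k}$ have nonzero cohomology in every
degree, although each $T_{n_k}$ is $2$-amenable and the stable homology
vanishes in positive degrees.

Both results come from one fact about the ordered set $\ZZ$. Its simplicial
chain complex can be deformed onto a complex of dimension one, but no
deformation onto a complex of finite dimension is at once bounded, local and
translation invariant. We show that an $n$-amenable algebra would produce such
a deformation if long intervals of $\ZZ$ could be mapped into it and then
recovered by a suitable retraction. In a triangular algebra a chain of
invariant subspaces provides the retraction. A self-adjoint algebra has no
useful chain of this kind, and there we use the path of a random walk of
unitaries. The failure of injectivity gives a spectral gap, and the gap gives
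positive operators which behave, on average, like a nest of projections along
the path.

Section 1 associates with each representation an explicit cocycle in each
degree. Section 2 gives a criterion for all these cocycles to be nontrivial,
and section 3 verifies the criterion in the two situations just described. The
remaining sections contain the applications, to self-adjoint algebras in
section 4, to subalgebras of groupoid $C^*$-algebras in section 5, and to limit
algebras and their stable homology in section 6.

Some comments on earlier work are in order. The simplicial identification in
finite dimensions is due to Gerstenhaber and Schack \cite{ger-sch}. Nuclear
$C^*$-algebras are amenable by a theorem of Haagerup \cite{haa2}, and injective
von Neumann algebras have trivial cohomology with dual normal coefficients by
the work of Johnson, Kadison and Ringrose \cite{jkr} and Connes \cite{con1};
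see \cite{sin-smi}. Higher amenability was developed by Effros and Kishimoto
\cite{eff-kis}, Paterson \cite{pat}, and, for triangular algebras, Paterson and
Smith \cite{pat-smi}. In Helemskii's theory \cite{hel} it is measured by the
weak bidimension; see \cite{lyk2} for a survey. As far as we know it has
remained undecided whether a non-nuclear $C^*$-algebra, the disc algebra, or
the algebra of an infinite nest can be $n$-amenable for some $n$. The
corresponding question for groups was raised by Monod \cite{mon}, whose
results, together with those of Gaboriau and Lyons \cite{gab-lyo}, give nonzero
bounded cohomology up to degree three. For special coefficients the picture is
quite different. Nest algebras have trivial cohomology with coefficients in
themselves, by Lance \cite{lan} and Christensen \cite{chr}, and the same is
proved for all von Neumann algebras in the recent preprint \cite{oai}. We do
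not use these results.

Three of the ideas below have antecedents. The descent in Lemma \ref{line} is
modelled on Sheinberg's theorem \cite{she} on the homological dimension of
amenable group algebras. The use of simplices lying along a line recalls the
aligned chains of Bucher and Monod \cite{buc-mon}. Lemma \ref{pingpong} is a
dual form of the hypertrace argument of Connes \cite{con1}.

We use the following terminology. Cochains are bounded multilinear maps and
$\delta$ is the Hochschild coboundary. By reduction of dimension \cite{joh} an
$n$-amenable algebra is $(n+1)$-amenable. The {\em weak dimension} $\wdim\ca$
is the least $m\ge0$ for which $\ca$ is $(m+1)$-amenable, or $\infty$ if there
is none. It is unchanged by adjoining a unit, and for unital algebras only
unital modules need be considered. A dual bimodule $X$ over a weak$^*$-closed
algebra is {\em normal} if $a\mapsto ax$ and $a\mapsto xa$ are
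weak$^*$-continuous for each $x\in X$. Digraphs are finite, reflexive and
transitive, and $A(G)$ is the span of the matrix units $e_{ij}$ for the edges
$(i,j)$ of $G$. The {\em height} of $G$ is the greatest length of a directed
path of edges whose reversals are not in $G$. This is the dimension of the
order complex of the associated partially ordered set, which we call the
{\em reduced complex} of $G$. It is homotopy equivalent to the complex
$\Delta(G)$ of \cite{pow2}.

We also need a standard normalisation (\cite{jkr}, and \cite{lyk1} in this
generality). If $\cd\subseteq\ca$ is an amenable closed subalgebra containing
the unit, then cohomology with dual coefficients can be computed from
$\cd$-multimodular cochains. After the usual normalisation at the unit this
takes the following form.
\begin{itemize}
\item[(N)] Each $n$-cocycle, $n\ge1$, with values in a unital dual bimodule is
cohomologous to a cocycle $\phi$ which vanishes whenever one of its arguments
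is in $\cd$, and which satisfies $\phi(\dots,ad,b,\dots)=\phi(\dots,a,db,\dots)$
for $d\in\cd$.
\end{itemize}

\section{Formulation of the Obstruction Cocycles}

In the first three sections $\ca$ is a unital Banach algebra and $\pi$ is a
unital contractive representation of $\ca$ on a Hilbert space $\ch$. We write
$a\xi$ and $a^*\xi$ for $\pi(a)\xi$ and $\pi(a)^*\xi$.

For $n\ge-1$ a {\em coefficient form} of order $n$ is an $(n+2)$-linear form
on $\ca$ of the type
\begin{equation}\label{coeff}
F(b_0,\dots,b_{n+1})=\langle b_0T_0b_1T_1\cdots T_nb_{n+1}\xi,\eta\rangle,
\end{equation}
where $T_0,\dots,T_n\in B(\ch)$ and $\xi,\eta\in\ch$. Let $X_n$ be the closed
span of these forms in the Banach space of bounded $(n+2)$-linear forms, and
let $Y_n=X_n^*$. For $a,b\in\ca$ put
\[
F^{a,b}(b_0,\dots,b_{n+1})=F(ab_0,b_1,\dots,b_n,b_{n+1}b),
\]
which is read as $F(ab_0b)$ when $n=-1$. In (\ref{coeff}) this replaces
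$\xi,\eta$ by $b\xi,a^*\eta$. So $Y_n$ is a dual bimodule, with
$\langle ayb,F\rangle=\langle y,F^{a,b}\rangle$.

For $n\ge0$ define $\beta:X_{n-1}\to X_n$ by
\[
(\beta F)(b_0,\dots,b_{n+1})=\sum_{i=0}^n(-1)^iF(b_0,\dots,b_ib_{i+1},\dots,b_{n+1}).
\]
On a coefficient form the $i$th term inserts the identity operator in position
$i$ of the list of operators $T_j$, so the range does lie in $X_n$. The adjoints
$\partial=\beta^*:Y_n\to Y_{n-1}$ are weak$^*$-continuous bimodule maps with
$\partial^2=0$. Hence
\[
Z_n(\pi)=\ker(\partial:Y_n\to Y_{n-1})
\]
is a dual bimodule.

Write $[b_0,\dots,b_{n+1}]\in Y_n$ for evaluation at $(b_0,\dots,b_{n+1})$,
and for $n\ge0$ define an $n$-cochain with values in $Y_n$ by
$\iota_n(a_1,\dots,a_n)=[1,a_1,\dots,a_n,1]$. Directly from the definitions,
\[
\partial\iota_0=[1],\qquad \partial\iota_n=\delta\iota_{n-1}\quad(n\ge1).
\]

\begin{definition}
For $n\ge1$ the $n$th {\em obstruction cocycle} of $\pi$ is
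$\kappa_n=\partial\iota_n=\delta\iota_{n-1}$, regarded as an $n$-cocycle with
values in $Z_{n-1}(\pi)$.
\end{definition}

\begin{lemma}\label{truncate}
If $\kappa_{m+1}$ is trivial in $H^{m+1}(\ca,Z_m(\pi))$, then there are
$n$-cochains $f_n$ with values in $Y_n$, for $n\ge0$, such that
\[
\partial f_0=[1],\qquad \partial f_n=\delta f_{n-1}\quad(n\ge1),\qquad
f_n=0\quad(n>m).
\]
\end{lemma}

\begin{proof}
Suppose that $\kappa_{m+1}=\delta\rho$ where $\partial\rho=0$. Take
$f_n=\iota_n$ for $n<m$, $f_m=\iota_m-\rho$, and $f_n=0$ for $n>m$.
\end{proof}

\begin{remark}\label{normal}
If $\ca$ is a weak$^*$-closed operator algebra and $\pi$ is
weak$^*$-continuous then the modules $Z_n(\pi)$ are normal. Indeed, fix
$y\in Y_n$ and the operators $T_j$ in (\ref{coeff}). Then $\langle y,F\rangle$
is a bounded sesquilinear function of $(\xi,\eta)$, say
$\langle S\xi,\eta\rangle$, and so
$\langle ayb,F\rangle=\langle aSb\xi,\eta\rangle$. This is weak$^*$-continuous
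in $a$ and in $b$, and the property passes to the closed span $X_n$.
\end{remark}

\section{Segments and Non-vanishing}

We begin with the fact about $\ZZ$. For $n\ge0$ let $W_n$ be the Banach space
of bounded $(n+1)$-linear forms on $c_0(\ZZ)$, and let $W_{-1}=\IC$. Let $p_k$
be the characteristic function of $[-k,k]$. For $w\in W_n$ and $0\le i\le n$
put
\[
(\partial_iw)(c_0,\dots,c_{n-1})=\lim_k\, w(c_0,\dots,c_{i-1},p_k,c_i,\dots,c_{n-1}).
\]
The limit exists since $c_0(\ZZ)^*=\ell^1(\ZZ)$. Every bounded operator from
$c_0(\ZZ)$ to $\ell^1(\ZZ)$ is compact, by Pitt's theorem. So for a bounded
bilinear form $w$ the numbers $w(p_k,p_l)$ converge as $l\to\infty$ uniformly
in $k$, and the two iterated limits agree. It follows that the contractions
$\partial_i$ satisfy the simplicial face relations, and that
$\partial=\sum(-1)^i\partial_i$ has square zero. Translation of $\ZZ$ by $r$
induces isometries $\tau_r$ of $W_n$ which commute with $\partial$ and move
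the support of a form by $(r,\dots,r)$.

An {\em $n$-simplex} is a sequence $\sigma=(t_0<\dots<t_n)$ of integers. Its
face $\sigma^i$ omits $t_i$, and for a function $g$ on $(n-1)$-simplices we
write $(\delta g)(\sigma)=\sum(-1)^ig(\sigma^i)$.

\begin{lemma}\label{line}
There is no sequence of bounded functions $g_n$ from $n$-simplices to $W_n$,
$n\ge0$, which is zero for all large $n$ and satisfies
\begin{equation}\label{chain}
\partial g_0=1,\qquad \partial g_n=\delta g_{n-1}\quad(n\ge1),
\end{equation}
together with $g_n(\sigma+r)=\tau_rg_n(\sigma)$ for all $r\in\ZZ$.
\end{lemma}

\begin{proof}
Suppose that there is such a sequence with $g_n=0$ for $n>m$, and choose it
with $m\ge0$ least. Then $\delta g_m=0$. If $m=0$ this says that $g_0$ is
constant. Its value is a translation invariant element of $W_0=\ell^1(\ZZ)$,
hence zero, contrary to $\partial g_0=1$.

Suppose that $m\ge1$. Using a Banach limit, applied pointwise to the forms,
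define
\[
u(t_0,\dots,t_{m-1})=(-1)^m\mathop{\rm LIM}_{t\to+\infty}\,g_m(t_0,\dots,t_{m-1},t)\in W_m.
\]
This function is bounded and commutes with translations. Taking the Banach
limit in the equation $(\delta g_m)(t_0,\dots,t_m,t)=0$ gives $\delta u=g_m$.
Put $g'_{m-1}=g_{m-1}-\partial u$. Then
\[
\partial g'_{m-1}=\partial g_{m-1},\qquad
\delta g'_{m-1}=\partial g_m-\partial\delta u=0.
\]
So $g_{m-1}$ and $g_m$ may be replaced by $g'_{m-1}$ and $0$, which contradicts
the choice of $m$.
\end{proof}

The next definition describes a copy of the interval $[0,N]$ inside $\ca$,
given by the elements $a_t$, together with a retraction onto it, given by $Q$.
Both are allowed to be random.

\begin{definition}\label{segment}
Let $I$ be a finite set and give $\Omega=I^N$ the uniform probability measure.
An {\em $\ep$-segment of length $N$} for $\pi$ consists of contractions
$a_1,\dots,a_N\in\ca$, unit vectors $\xi_0,\dots,\xi_N\in\ch$ and a unital
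linear contraction $Q:\ell^\infty(\ZZ)\to B(\ch)$, all depending on
$\omega\in\Omega$, with the following properties.

(i) The element $a_t$ depends only on $\omega_t$, and
$\|a_t\xi_t-\xi_{t-1}\|\le\ep$ for all $t$ and $\omega$.

(ii) For $0\le s\le t\le N$, $n\ge0$, and $c_0,\dots,c_n\in\ell^\infty(\ZZ)$
let $F_{s,t}(c_0,\dots,c_n)$ be the random coefficient form
\[
(b_0,\dots,b_{n+1})\mapsto
\langle b_0Q(c_0)b_1\cdots Q(c_n)b_{n+1}\xi_t,\xi_s\rangle .
\]
If all the $c_j$ are contractions and one of them vanishes on $[s,t]$ then, for
each fixed value of $(\omega_{s+1},\dots,\omega_t)$, the average of this form
over the other coordinates has norm at most $(n+1)\ep$.

We say that $\pi$ {\em has long segments} if there is an $\ep$-segment of
length $N$ for every $\ep>0$ and every $N$.
\end{definition}

\begin{theorem}\label{criterion}
If $\pi$ has long segments then $\kappa_n$ is nontrivial in
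$H^n(\ca,Z_{n-1}(\pi))$ for every $n\ge1$. In particular $\wdim\ca=\infty$.
\end{theorem}

\begin{proof}
Suppose not, and let $(f_n)$ be given by Lemma \ref{truncate}. We construct a
sequence of the kind excluded by Lemma \ref{line}.

Fix an $\ep$-segment of length $N$ and put $a_{s,t}=a_{s+1}\cdots a_t$ for
$s<t$. By (i),
\begin{equation}\label{ends}
\|a_{s,t}\xi_t-\xi_s\|\le N\ep,\qquad
\|a_{s,t}^*\xi_s-\xi_t\|^2\le2-2\,{\rm Re}\langle a_{s,t}\xi_t,\xi_s\rangle\le2N\ep.
\end{equation}
For a simplex $\sigma=(t_0<\dots<t_n)$ in $[0,N]$ write
$a_\sigma=(a_{t_0,t_1},\dots,a_{t_{n-1},t_n})$ and define a multilinear form on
$\ell^\infty(\ZZ)$, of norm at most $\|f_n\|$, by
\[
G_n(\sigma)(c_0,\dots,c_n)=
\EE\,\big\langle f_n(a_\sigma),\,F_{t_0,t_n}(c_0,\dots,c_n)\big\rangle .
\]
Since $Q(1)=1$ and $\partial f_0=[1]$ we have $G_0(t)(1)=1$. For $n\ge1$ and
$c=(c_0,\dots,c_{n-1})$ we have, similarly,
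\begin{align*}
\sum_{i=0}^n(-1)^iG_n(\sigma)(c_0,\dots,c_{i-1},1,c_i,\dots,c_{n-1})
&=\EE\,\big\langle f_n(a_\sigma),\,\beta F_{t_0,t_n}(c)\big\rangle\\
&=\EE\,\big\langle(\delta f_{n-1})(a_\sigma),\,F_{t_0,t_n}(c)\big\rangle .
\end{align*}
Expand the Hochschild coboundary. For $0<i<n$ the $i$th term is exactly
$(-1)^iG_{n-1}(\sigma^i)(c)$. The term with $i=0$ differs from
$G_{n-1}(\sigma^0)(c)$ only in having $a_{t_0,t_1}^*\xi_{t_0}$ in place of
$\xi_{t_1}$. The term with $i=n$ differs from $(-1)^nG_{n-1}(\sigma^n)(c)$ only
in having $a_{t_{n-1},t_n}\xi_{t_n}$ in place of $\xi_{t_{n-1}}$. By
(\ref{ends}) both errors tend to zero with $\ep$.

Moreover $f_n(a_\sigma)$ depends only on $\omega_{t_0+1},\dots,\omega_{t_n}$.
So (ii) gives
\[
|G_n(\sigma)(c_0,\dots,c_n)|\le(n+1)\,\ep\,\|f_n\|
\]
whenever the $c_j$ are contractions and one of them vanishes on $[t_0,t_n]$.

Keeping $N$ fixed, take a pointwise limit along an ultrafilter as $\ep\to0$,
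and call it $G_n^N(\sigma)$. This form depends only on the restrictions of its
arguments to $[t_0,t_n]$. It may therefore be viewed as an element of $W_n$
supported in $[t_0,t_n]^{n+1}$, and on such elements $\partial_i$ is insertion
of the constant function $1$. Thus the functions $G_n^N$ satisfy (\ref{chain})
on the simplices of $[0,N]$.

Finally, for any $n$-simplex $\sigma$ in $\ZZ$ put
\[
g_n(\sigma)=\lim_N\ \frac1N\sum_{r:\ \sigma+r\subseteq[0,N]}\tau_{-r}\,G_n^N(\sigma+r),
\]
the limit being along a fixed free ultrafilter. All the terms have norm at most
$\|f_n\|$ and lie in the finite-dimensional space of forms supported in
$[t_0,t_n]^{n+1}$. So the limit exists in norm and commutes with $\partial$.
The sum has $N+O(1)$ terms, and replacing $\sigma$ by a face or by a fixed
translate changes its index set by $O(1)$ elements. Hence $(g_n)$ satisfies
(\ref{chain}) and commutes with translations. Since $\|g_n(\sigma)\|\le\|f_n\|$
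and $f_n=0$ for large $n$, this contradicts Lemma \ref{line}.
\end{proof}

\section{Identifications of Segments}

The first source of segments is triangularity. No randomness is needed here.

\begin{theorem}\label{nest}
Suppose that for each $N$ there are closed invariant subspaces
$0=\ch_{-1}\subseteq\ch_0\subseteq\dots\subseteq\ch_N$ for $\pi$, unit vectors
$\xi_t\in\ch_t\ominus\ch_{t-1}$, and contractions $a_1,\dots,a_N\in\ca$ with
$a_t\xi_t=\xi_{t-1}$. Then $\pi$ has long segments.
\end{theorem}

\begin{proof}
We may enlarge $\ch_N$ to $\ch$. Let $E_r$ be the projection onto
$\ch_r\ominus\ch_{r-1}$, let $I$ be a singleton, and put
$Q(c)=\sum_{r=0}^Nc(r)E_r$. If $S$ and $T$ are operators leaving every $\ch_r$
invariant then $\langle SE_rT\xi_t,\xi_s\rangle=0$ unless $s\le r\le t$. So
$F_{s,t}(c_0,\dots,c_n)=0$ when some $c_j$ vanishes on $[s,t]$.
\end{proof}

\begin{corollary}
For the nest algebra $\ca$ of an infinite nest, and for each $n\ge1$, there is a
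dual normal bimodule $X$ with $H^n(\ca,X)\ne0$.
\end{corollary}

\begin{proof}
Choose strictly increasing subspaces $\ch_t$ from the nest, and unit vectors
$\xi_t\in\ch_t\ominus\ch_{t-1}$. The rank one partial isometry taking $\xi_t$ to
$\xi_{t-1}$ belongs to $\ca$. Apply Theorems \ref{nest} and \ref{criterion} and
Remark \ref{normal}.
\end{proof}

The second source is a spectral gap in the commutant. For a unitary $v$ on
$\ch$ we identify $v\ot\bar v$ with the operator $S\mapsto vSv^*$ on the
Hilbert--Schmidt class. In the next lemma one should think of the regular
representation of a free group with many generators $v_i$, where $P_i$ is the
projection onto the words beginning with $v_i$. The lemma produces a substitute
for these projections when no free group is available.

\begin{lemma}\label{pingpong}
Let $(v_i)_{i\in I}$ be a finite family of unitaries on $\ch$ with
$\|\EE_i\,v_i\ot\bar v_i\|\le\gamma$, where $\EE_i$ is the average over $I$.
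Then there are operators $0\le P_i\le1$ such that
\[
\|\EE_i\,P_i\|+\|\EE_i\,v_i^*(1-P_i)v_i\|\le\gamma .
\]
\end{lemma}

\begin{proof}
For density operators $\rho$ and $\rho'$, the Powers--St\o rmer inequality
$\|\rho^{1/2}-\rho'^{1/2}\|_2^2\le\|\rho-\rho'\|_1$ of \cite{pow-sto} gives
\[
\min_{0\le P\le1}\big(\Tr\rho P+\Tr\rho'(1-P)\big)
=1-\tfrac12\|\rho-\rho'\|_1\le\Tr\rho^{1/2}\rho'^{1/2}.
\]
Apply this to $\rho$ and $v_i\rho'v_i^*$ for each $i$, and average. We obtain
\[
\min_{(P_i)}\ \EE_i\big(\Tr\rho P_i+\Tr\rho'v_i^*(1-P_i)v_i\big)
\le\EE_i\Tr\rho^{1/2}v_i\rho'^{1/2}v_i^*\le\gamma .
\]
The function being minimised is affine in $(\rho,\rho')$, and it is affine and
continuous on the weak$^*$-compact convex set of families $(P_i)$. By the
minimax theorem a single family achieves the bound $\gamma$ for all $\rho$ and
$\rho'$. Now take the supremum over $\rho$ and $\rho'$.
\end{proof}

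\begin{theorem}\label{gap}
Suppose that $v_1,\dots,v_q$ are unitaries on $\ch$ which commute with
$\pi(\ca)$, and that

(a) $\|\sum_jv_j\ot\bar v_j\|<q$,

(b) for every $\ep>0$ there are a unit vector $\xi$ and contractions
$x_1,\dots,x_q\in\ca$ with $\|x_jv_j\xi-\xi\|\le\ep$ for all $j$.

\noindent Then $\pi$ has long segments.
\end{theorem}

\begin{proof}
Fix $N$ and $\ep$, and choose $\gamma>0$ with $3N\sqrt\gamma\le\ep$. Let
$I=\{1,\dots,q\}^k$, and for a word $i=(j_1,\dots,j_k)$ put
$v_i=v_{j_1}\cdots v_{j_k}$. By (a) we can choose $k$ so that
$\|\EE_i\,v_i\ot\bar v_i\|\le\gamma$. Let $(P_i)_{i\in I}$ be given by Lemma
\ref{pingpong}. Apply (b) with $\ep/k$ and put $x_i=x_{j_1}\cdots x_{j_k}$. As
$x_iv_i$ is the product of the contractions $x_{j_l}v_{j_l}$, we have
$\|x_iv_i\xi-\xi\|\le\ep$ for all $i\in I$.

For $\omega\in I^N$ define $w_0=1$, $w_t=v_{\omega_1}\cdots v_{\omega_t}$, and
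\[
a_t=x_{\omega_t},\qquad \xi_t=w_t\xi,\qquad R_t=w_{t-1}P_{\omega_t}w_{t-1}^* .
\]
Since $a_t\xi_t=w_{t-1}x_{\omega_t}v_{\omega_t}\xi$, condition (i) of
Definition \ref{segment} holds. Define $Q=Q_0$ by the downward recursion
\begin{equation}\label{recursion}
Q_N(c)=c(N)1,\qquad
Q_{r-1}(c)=c(r-1)(1-R_r)+R_r^{1/2}Q_r(c)R_r^{1/2}.
\end{equation}
Each $Q_r$ is unital and positive, and so contractive.

To prove (ii) fix $s\le t$ and the coordinates $\omega_{s+1},\dots,\omega_t$.
Let $\EE'$ be the average over the other coordinates, and call a quantity
{\em constant} if it does not depend on them. For a random operator $T$ put
\[
|T|_2=\sup\,(\EE'\|T\zeta\|^2)^{1/2},
\]
the supremum being over constant unit vectors $\zeta$. If $S,T$ are random
contractions and $S_0,T_0$ are constant contractions then the identity
$ST-S_0T_0=S(T-T_0)+(S-S_0)T_0$ shows that
\begin{equation}\label{product}
|ST-S_0T_0|_2\le|S-S_0|_2+|T-T_0|_2 .
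\end{equation}

Put $R_r'=w_s^*R_rw_s$ and $Q'(c)=w_s^*Q(c)w_s$. Then $Q'$ is obtained from the
operators $R'_r$ by (\ref{recursion}). Because $w_s$ commutes with $\pi(\ca)$,
the form $F_{s,t}(c_0,\dots,c_n)$ has the values
\begin{equation}\label{moved}
\langle b_0Q'(c_0)b_1\cdots Q'(c_n)b_{n+1}\,w_s^*w_t\xi,\ \xi\rangle ,
\end{equation}
and here both $w_s^*w_t\xi$ and $\xi$ are constant. Now
\begin{align*}
R_r'&=uP_{\omega_r}u^*, & u&=v_{\omega_{s+1}}\cdots v_{\omega_{r-1}}, && \mbox{if } r>s,\\
1-R_r'&=u^*v_{\omega_r}^*(1-P_{\omega_r})v_{\omega_r}u, & u&=v_{\omega_{r+1}}\cdots v_{\omega_s}, && \mbox{if } r\le s.
\end{align*}
So $R_r'$ is constant for $s<r\le t$. In both formulae $u$ does not involve
$\omega_r$. Averaging over $\omega_r$ first, we find that $\EE'R_r'\le\gamma$
for $r>t$ and $\EE'(1-R_r')\le\gamma$ for $r\le s$.

Let $R_r''$ be the constant operator $1$, $R_r'$ or $0$, according as $r\le s$,
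$s<r\le t$ or $r>t$. On $[0,1]$ we have $\lambda^2\le\lambda$ and
$(1-\lambda^{1/2})^2\le(1-\lambda)^2\le1-\lambda$, and therefore
\[
|R_r'-R_r''|_2\le\sqrt\gamma,\qquad |(R_r')^{1/2}-(R_r'')^{1/2}|_2\le\sqrt\gamma
\]
for every $r$. Let $Q''$ be the constant map obtained from the $R_r''$ by
(\ref{recursion}). By (\ref{product}) each step of the recursion adds an error
of at most $3\sqrt\gamma$, so
\[
|Q'(c)-Q''(c)|_2\le3N\sqrt\gamma\le\ep\qquad(\|c\|\le1).
\]
Also $Q''(c)=0$ if $c$ vanishes on $[s,t]$. Indeed the steps with $r\le s$ have
no effect, and $Q''_t(c)=c(t)1$.

Suppose that the $b_j$ and $c_j$ are contractions. By (\ref{product}), replacing
$Q'$ by $Q''$ changes the average of (\ref{moved}) by at most $(n+1)\ep$. If some
$c_j$ vanishes on $[s,t]$ the new expression is zero. This proves (ii).
\end{proof}

A first consequence is that the bounded cohomological dimension of a discrete
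group, taken over dual coefficients, is either $0$ or $\infty$.

\begin{corollary}
Let $\Gamma$ be a non-amenable discrete group. Then $\wdim\ell^1(\Gamma)=\infty$,
and for each $n\ge1$ there is a dual isometric Banach $\Gamma$-module $V$ with
$H^n_b(\Gamma,V)\ne0$.
\end{corollary}

\begin{proof}
Let $\pi$ and $\rho$ be the left and right regular representations. By Kesten's
criterion there are $g_1,\dots,g_q$ with $\|\sum\rho(g_j)\|<q$. Since
$\rho\ot\bar\rho$ is a multiple of $\rho$, the unitaries $v_j=\rho(g_j)$ satisfy
(a). They satisfy (b) with $x_j=g_j$ and with $\xi$ the basis vector at the
identity. Finally $H^n(\ell^1(\Gamma),X)\cong H^n_b(\Gamma,X)$ for a unital
bimodule $X$, where $\Gamma$ acts by conjugation \cite{joh}.
\end{proof}

\section{$C^*$-algebras and von Neumann Algebras}

We use the following criterion of Haagerup \cite[Lemma 2.2]{haa3}, which for
factors is due to Connes \cite{con1}. If a finite von Neumann algebra $\cn$ is
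not injective, then there are a nonzero central projection $p$ and unitaries
$u_1,\dots,u_q$ in $\cn p$ with $\|\sum u_j\ot\bar u_j\|_{\min}<q$.

\begin{proposition}\label{noninj}
Let $\cm$ be a von Neumann algebra which is not injective. There is a normal
unital representation $\pi$ of $\cm$ with the following property. If
$\theta:\ca\to\cm$ is a unital contractive homomorphism which maps the unit ball
of $\ca$ onto a $\sigma$-strongly dense subset of the unit ball of $\cm$, then
$\pi\circ\theta$ has long segments.
\end{proposition}

\begin{proof}
We first find a central projection $z$ and a semifinite, non-injective von
Neumann subalgebra $\cn\subseteq\cm z$ which is the range of a conditional
expectation, not necessarily normal. If the finite summand of $\cm$ is not
injective, take this for both $\cm z$ and $\cn$. Otherwise let $\cm z$ be the
properly infinite summand, and let $\cn$ be its crossed product by a modular
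group. By Takesaki duality \cite{tak}, $\cn$ is semifinite and
$\cm z\cong\cn\rtimes\IR$. Each of $\cm z$ and $\cn$ is thus the fixed point
algebra of a dual action of $\IR$ on the other, and an invariant mean on $\IR$
provides conditional expectations in both directions. In particular $\cn$ is
not injective.

The finite projections $e$ of $\cn$ form a net increasing to $z$. If every
$e\cn e$ were injective, with projection $E_e$, then a point-weak$^*$ cluster
point of the maps $T\mapsto E_e(eTe)$ would be a projection of norm one onto
$\cn$. So Haagerup's criterion applies to some $e\cn e$. We obtain a nonzero
finite projection $p\in\cn$ and unitaries $u_1,\dots,u_q\in p\cn p$ with
$\|\sum u_j\ot\bar u_j\|_{\min}<q$.

Composing the expectation of $p\cm p$ onto $p\cn p$ with a tracial state gives
a state on $p\cm p$ which is invariant under each $\Ad u_j$. It is the weak$^*$
limit of a net of normal states $\psi_\alpha$, and then
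$\psi_\alpha\circ\Ad u_j^*-\psi_\alpha\to0$ weakly in the predual. Taking convex
combinations we find, for any $\ep>0$, a normal state $\psi$ on $p\cm p$ with
\[
\|\psi\circ\Ad u_j^*-\psi\|<\ep^2\qquad(1\le j\le q).
\]

Let $L^2(\cm)$ be the standard form, with conjugation $J$, and let $\xi$ be the
vector of the positive cone which represents the state $x\mapsto\psi(pxp)$.
Then $JpJ\xi=\xi$. The vector $u_jJu_jJ\xi$ is also in the positive cone, and
represents $x\mapsto\psi(u_j^*xu_j)$. For vectors of the cone the square of the
distance is at most the distance between the associated functionals
\cite{haa1}. Hence
\[
\|u_jJu_jJ\xi-\xi\|<\ep .
\]
Let $\pi$ be the representation of $\cm$ on $\ch=JpJL^2(\cm)$, and let $v_j$ be
the restriction of $Ju_jJ$ to $\ch$. These are unitaries which commute with
$\pi(\cm)$ and do not depend on $\ep$. Condition (a) of Theorem \ref{gap} holds
since $x\mapsto JxJ|_\ch$ is a faithful conjugate-linear representation of
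$p\cm p$. Condition (b) follows on approximating each $u_j$ by $\theta(x_j)$
with $\|x_j\|\le1$.
\end{proof}

\begin{theorem}\label{cstar}
Let $n\ge1$.

(i) A $C^*$-algebra is $n$-amenable if and only if it is nuclear. Thus the weak
dimension of a $C^*$-algebra is either $0$ or $\infty$.

(ii) A von Neumann algebra $\cm$ has $H^n(\cm,X)=0$ for every dual normal
bimodule $X$ if and only if it is injective.
\end{theorem}

\begin{proof}
The sufficiency of nuclearity and of injectivity are the known results recalled
in the introduction. If $\cm$ is not injective, apply Proposition \ref{noninj}
with $\theta$ the identity map, followed by Theorem \ref{criterion} and Remark
\ref{normal}. If $\cb$ is a $C^*$-algebra which is not nuclear we may assume that
it is unital. Then $\cb^{**}$ is not injective \cite{cho-eff}, and by
Kaplansky's density theorem the proposition applies to the inclusion
$\cb\to\cb^{**}$.
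\end{proof}

The stable homology of $A(G)\ot\cb$ is
$H_*(\Delta(G))\ot K_0(\cb)$, under the hypotheses of
\cite[Theorem 2.1]{pow2}. The Hochschild dimension depends on $\cb$ in an
entirely different way.

\begin{corollary}
Let $G$ be a digraph of height $h$ and let $\cb$ be a unital $C^*$-algebra. Then
$\wdim(A(G)\ot\cb)\le h$ if $\cb$ is nuclear, and
$\wdim(A(G)\ot\cb)=\infty$ otherwise.
\end{corollary}

\begin{proof}
If $\cb$ is nuclear apply (N) with $\cd=(A(G)\cap A(G)^*)\ot\cb$. A normalised
$n$-cocycle vanishes on tensors $e_{ij}\ot b$ unless the $n$ edges involved form
a directed path and none of them is reversible. It is therefore zero for $n>h$.
In any case compression to a diagonal block is a homomorphism onto some
$M_r\ot\cb$, which maps ball onto ball. If $\cb$ is not nuclear then Proposition
\ref{noninj} applies with $\cm=(M_r\ot\cb)^{**}$.
\end{proof}

\section{Subalgebras of Groupoid $C^*$-algebras}

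Let $\cg$ be a second countable, locally compact, Hausdorff \'etale groupoid with
compact unit space $\cg^0$, and with range and source maps $r$ and $s$. Let
$P\subseteq\cg$ be an open set which contains $\cg^0$ and is closed under
multiplication. Following Muhly and Solel \cite{muh-sol}, write $A(P)$ for the
closure of $C_c(P)$ in $C^*_r(\cg)$.

The set $P_0=P\cap P^{-1}$ is an open subgroupoid. The closure $\cd$ of
$C_c(P_0)$ is $C_r^*(P_0)$, and this is nuclear if and only if $P_0$ is amenable
\cite[Theorem 5.6.18]{bro-oza}. Call the elements of $P\setminus P_0$
{\em strict}. If $g,g'\in P$ and $gg'\in P_0$ then $g^{-1}=g'(gg')^{-1}\in P$,
and likewise for $g'$. So a product of elements of $P$ is strict as soon as one
factor is. The {\em height} of $P$ is the supremum of the lengths $n\ge0$ of
composable strings $(g_1,\dots,g_n)$ of strict elements.

\begin{theorem}\label{groupoid}
The algebra $A(P)$ is $n$-amenable for some $n$ if and only if $P$ has finite
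height and $P_0$ is amenable. In this case $\wdim A(P)$ is at most the height
of $P$.
\end{theorem}

\begin{proof}
Suppose first that the height is infinite. Let $(g_1,\dots,g_N)$ be a composable
string of strict elements. Put $x=s(g_N)$ and $\gamma_t=g_{t+1}\cdots g_N$, with
$\gamma_N=x$. In the regular representation on $\ell^2(s^{-1}(x))$ the subspaces
$\ch_t=\ell^2(P\gamma_t)$ are invariant for $A(P)$. They increase, since
$\gamma_{t-1}=g_t\gamma_t$, and $\gamma_t\notin P\gamma_{t-1}$, since
$g_t^{-1}\notin P$. So the basis vector $\xi_t$ at $\gamma_t$ lies in
$\ch_t\ominus\ch_{t-1}$. Choose $a_t\in C_c(P)$ supported in a bisection, with
$a_t(g_t)=1=\|a_t\|_\infty$. Then $\|a_t\|=1$ and $a_t\xi_t=\xi_{t-1}$. Theorem
\ref{nest} applies to the direct sum of the regular representations, and so
$\wdim A(P)=\infty$.

Suppose next that the height $h$ is finite and that $P_0$ is not amenable. For
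$x\in\cg^0$ let $\lambda(x)$ be the greatest length of a composable string of
strict elements whose last term has source $x$. The set of such strings of a
given length, with arbitrary source, is $\sigma$-compact, and so $\lambda$ is a
Borel function. A strict element can be appended to a string, and an element of
$P_0$ can be absorbed into its last term. Hence
\[
\lambda(r(g))<\lambda(s(g))\quad(g\in P\setminus P_0),\qquad
\lambda(r(g))=\lambda(s(g))\quad(g\in P_0).
\]
Let $e_0,\dots,e_h\in C(\cg^0)^{**}\subseteq C_r^*(\cg)^{**}$ be the
characteristic functions of the level sets of $\lambda$. If $f\in C_c(U)$, where
$U\subseteq P$ is an open bisection, then $e_kfe_l=f1_S$ with
\[
S=\{s(g):g\in U,\ \lambda(r(g))=k,\ \lambda(s(g))=l\}.
\]
Thus $e_kA(P)e_l=0$ for $k>l$, and so $\theta(a)=\sum_ke_kae_k$ is a unital
contractive homomorphism on $A(P)$. Moreover $\theta(f)=f1_{s(U\cap P_0)}$, which
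is a strong limit of elements of $C_c(P_0)$ because $s(U\cap P_0)$ is open. So
$\theta$ maps $A(P)$ into $\cd^{**}$, and it is the identity on $\cd$. As
$\cd^{**}$ is not injective, Kaplansky's theorem and Proposition \ref{noninj}
give $\wdim A(P)=\infty$.

Finally suppose that $h$ is finite and $P_0$ is amenable. Then $\cd$ is amenable.
Let $n>h$ and let $\phi$ be an $n$-cocycle normalised as in (N). We show that
$\phi(f_1,\dots,f_n)=0$ for all $f_i\in C_c(P)$. Any point of $P^n$ either fails
to be composable or has a coordinate in $P_0$. It therefore has a neighbourhood
$V_1\times\dots\times V_n$ such that, for some $i$, either $s(V_i)$ and
$r(V_{i+1})$ have disjoint closures or $V_i\subseteq P_0$. By compactness and
partitions of unity we may assume that the product of the supports of the $f_i$
lies in one such neighbourhood. In the first case there is $d\in C(\cg^0)$ with
$f_id=f_i$ and $df_{i+1}=0$. In the second case $f_i\in\cd$. In both cases
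$\phi(f_1,\dots,f_n)=0$.
\end{proof}

\begin{example}
Let $\cg$ be the transformation groupoid of a homeomorphism of a nonempty
compact metric space $K$, and let $P=K\times\ZZ_+$. Then $A(P)$ is the
semicrossed product, and the height is infinite. So no such semicrossed product
is $n$-amenable for any $n$. When $K$ is a point this is the disc algebra.
\end{example}

\section{Limit Algebras}

Let $\ca=\varinjlim A(G_k)$ be a {\em regular limit algebra}, that is, the closed
limit of a system of digraph algebras whose embeddings are star-extendible and
map matrix units to sums of matrix units. We take the embeddings to be unital.
Let $\cc$ be the limit of the diagonal masas. Then $\ca=A(P)$, where $P$ is the
{\em spectrum} of $(\ca,\cc)$, an open subrelation of the AF equivalence relation
of $C^*(\ca)$ \cite{pow-book}. The stable homology is given by
\begin{equation}\label{stable}
H_n(\ca;\cc)=\varinjlim H_n(\Delta(G_k))
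\end{equation}
according to \cite[Theorem 2.5]{pow2}.

\begin{theorem}\label{limit}
The following are equivalent for a regular limit algebra $\ca$.

(i) $\ca$ is $n$-amenable for some $n$.

(ii) The spectrum has finite height.

(iii) $\ca$ has a regular presentation whose reduced complexes have bounded
dimension.

\noindent If the height is $h<\infty$ then $\wdim\ca\le h$ and $H_n(\ca;\cc)=0$
for $n>h$. If in addition $H_h(\ca;\cc)\ne0$ then $\wdim\ca=h$.
\end{theorem}

\begin{proof}
Open subgroupoids of an AF relation are amenable. So Theorem \ref{groupoid} gives
the equivalence of (i) and (ii), for any presentation, and the bound
$\wdim\ca\le h$. A string of strict elements appears in some $G_k$ as a path of
irreversible edges, and so (iii) implies (i).

Suppose that the height is $h<\infty$. A component of $G_k$, with vertex set $V$,
determines a compact open subrelation homeomorphic to $V\times V\times U$, with
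$U$ compact and totally disconnected, and each edge $(i,j)$ gives a subset
$\{(i,j)\}\times U$ of $P$. Suppose that the component contains a path of $h+1$
irreversible edges. Over each point of $U$ one of these edges lies in the open
set $P^{-1}$. Partition $U$ into finitely many clopen sets over each of which one
fixed edge of the path lies in $P^{-1}$. Over each of these sets adjoin the
reversed edge and take the transitive closure. This gives a larger digraph
subalgebra of $\ca$, in which the component has been replaced by finitely many
components with the same vertex set and more edges. The process must stop, and
it does so at a digraph algebra $A_k'\supseteq A(G_k)$ of height at most $h$. The
matrix units of $A_k'$ are characteristic functions of compact open subsets of
$P$, and so they are sums of matrix units of $A(G_l)$ for large $l$. A
subsequence of $(A_k')$ is therefore a regular presentation with the same masa.
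This proves (iii), and by (\ref{stable}) it shows that $H_n(\ca;\cc)=0$ for
$n>h$.

Now suppose that $h\ge1$ and $H_h(\ca;\cc)\ne0$. Some homology class, carried by
a single component of some $G_k$, then survives at all later stages. Its image
at stage $l$ is the sum of its images along the paths of the Bratteli diagram. By
K\"onig's lemma there is an infinite path along which it never vanishes. The
union of the components on this path is an orbit $O$, preordered by $P$. Thus the
order complex of the associated partially ordered set carries a nonzero
$h$-cycle $y$. Let $\alpha_0<\dots<\alpha_h$ be a simplex occurring in $y$, let
$E_j$ be the projection of $\ell^2(O)$ onto the span of the class $\alpha_j$, and
put
\[
\phi(a_1,\dots,a_h)=E_0a_1E_1\cdots a_hE_h\in B(\ell^2(O)).
\]
The chain is maximal, and so for $a,b\in\ca$ we have
\[
aE_0=E_0aE_0,\quad E_ha=E_haE_h,\quad
E_{j-1}abE_j=E_{j-1}a(E_{j-1}+E_j)bE_j .
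\]
With these substitutions $\delta\phi$ telescopes to zero.

Choose a point in each class which occurs in $y$. For large $l$ these points are
vertices of one component of $G_l$, and all the relations among them are edges.
Let $\chi_x$ be the basis vector at $x$. The map which sends an $n$-cochain
$\psi$ to the simplicial cochain
\[
(x_0<\dots<x_n)\mapsto
\langle\psi(e_{x_0x_1},\dots,e_{x_{n-1}x_n})\chi_{x_n},\chi_{x_0}\rangle
\]
commutes with coboundaries. It sends $\phi$ to the characteristic function of the
chosen simplex, which does not annihilate $y$. Hence
$H^h(\ca,B(\ell^2(O)))\ne0$.
\end{proof}

\begin{example}
For a regular limit of upper triangular matrix algebras $T_{n_k}$, with
$n_k\to\infty$, the orbits are infinite and totally ordered. Such an algebra has
infinite weak dimension, while $H_n(\ca;\cc)=0$ for all $n\ge1$ because each
$\Delta(G_k)$ is a simplex. In contrast, regular limits of the cycle algebras and
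cube algebras of \cite{pow2} have height at most one, and so they are
$2$-amenable.
\end{example}

Theorem \ref{limit} concerns the dimension of the cohomology theory, and it does
not compute the groups $H^n(\ca,\ca)$. At the end of section 2 of \cite{pow2} it
is suggested that stable homology is closely related to {\em essential}
cohomology, in which the coboundaries are replaced by their point-norm closure.
Our last example shows that, if the closure is taken on all of $\ca$, the first
can vanish without the second, even in height one.

\begin{example}
Let $T$ be the odometer on $K=\{0,1\}^{\mathbb N}$, with invariant measure $\mu$,
and let $\cc=C(K)$ be the diagonal of the $2^\infty$ UHF algebra. Let $U$ be the
set of points with first digit $0$, and for $k\ge2$ let $U_k\subseteq U$ consist
of the points whose first nonzero digit is in place $k$. Let $v_1$ be the partial
isometry supported on $\{(x,Tx):x\in U\}$, and let $v_k$, for $k\ge2$, be that
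supported on $\{(x,T^{-1}x):x\in U_k\}$. The closed span $\ca$ of $\cc$ and the
spaces $\cc v_k$ is a regular limit algebra in which $\cc v_k\cc v_l=0$. Its
$k$th complex is a path on $2^k$ vertices, and so $H_n(\ca;\cc)=0$ for $n\ge1$.

Let $D={\rm id}-E$, where $E$ is the canonical conditional expectation onto
$C^*(\cc,v_1)$. Then $D$ is zero on $\cc+\cc v_1$ and is the identity on
$\cc v_k$ for $k\ge2$, so it is a bounded derivation of $\ca$. The $v_k$ with
$k\ge2$ have orthogonal domains and orthogonal ranges, and so
$a=\sum_{k\ge2}v_k/k$ belongs to $\ca$. Suppose that the inner derivation
$[b,\,\cdot\,]$ is within $\ep$ of $D$ at both $v_1$ and $a$. If $f\in C(K)$ is
the diagonal part of $b$ then
\[
|f(x)-f(Tx)|\le\ep,\qquad |f(x)-f(T^{-1}x)-1|\le k\ep\qquad(x\in U_k).
\]
Since $TU=T^{-1}U$, the function $f\circ T-f\circ T^{-1}$ has integral zero over
$U$. Hence $\frac12\le\ep\sum_{k\ge2}(k+1)2^{-k}=2\ep$. So $D$ is not a
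point-norm limit of inner derivations.
\end{example}

\begin{thebibliography}{99}

\bibitem{bro-oza} N. P. Brown and N. Ozawa, {\em $C^*$-Algebras and
Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.

\bibitem{buc-mon} M. Bucher and N. Monod, The bounded cohomology of $SL_2$ over
local fields and $S$-arithmetic groups, Int. Math. Res. Not. (2019).

\bibitem{cho-eff} M.-D. Choi and E. G. Effros, Nuclear $C^*$-algebras and
injectivity: the general case, Indiana Univ. Math. J. 26 (1977), 443--446.

\bibitem{chr} E. Christensen, Derivations of nest algebras, Math. Ann. 229
(1977), 155--161.

\bibitem{con1} A. Connes, Classification of injective factors, Ann. of Math. 104
(1976), 73--115.

\bibitem{con2} A. Connes, On the cohomology of operator algebras, J. Funct.
Anal. 28 (1978), 248--253.

\bibitem{eff-kis} E. G. Effros and A. Kishimoto, Module maps and
Hochschild--Johnson cohomology, Indiana Univ. Math. J. 36 (1987), 257--276.

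\bibitem{gab-lyo} D. Gaboriau and R. Lyons, A measurable-group-theoretic solution
to von Neumann's problem, Invent. Math. 177 (2009), 533--540.

\bibitem{ger-sch} M. Gerstenhaber and S. D. Schack, Simplicial cohomology is
Hochschild cohomology, J. Pure Appl. Algebra 30 (1983), 143--156.

\bibitem{haa1} U. Haagerup, The standard form of von Neumann algebras, Math.
Scand. 37 (1975), 271--283.

\bibitem{haa2} U. Haagerup, All nuclear $C^*$-algebras are amenable, Invent.
Math. 74 (1983), 305--319.

\bibitem{haa3} U. Haagerup, Injectivity and decomposition of completely bounded
maps, Lecture Notes in Math. 1132, Springer, 1985, 170--222.

\bibitem{hel} A. Ya. Helemskii, {\em The Homology of Banach and Topological
Algebras}, Kluwer, 1989.

\bibitem{joh} B. E. Johnson, Cohomology in Banach algebras, Mem. Amer. Math. Soc.
127 (1972).

\bibitem{jkr} B. E. Johnson, R. V. Kadison and J. R. Ringrose, Cohomology of
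operator algebras III, Bull. Soc. Math. France 100 (1972), 73--96.

\bibitem{lan} E. C. Lance, Cohomology and perturbations of nest algebras, Proc.
London Math. Soc. 43 (1981), 334--356.

\bibitem{lyk1} Z. A. Lykova, Relative cohomology of Banach algebras, J. Operator
Theory 41 (1999), 23--53.

\bibitem{lyk2} Z. A. Lykova, Higher-dimensional amenability of Banach algebras,
lecture at the Fields Institute, Toronto, 20 May 2014.

\bibitem{mon} N. Monod, An invitation to bounded cohomology, Proceedings of the
International Congress of Mathematicians, Madrid 2006, vol. II, 1183--1211.

\bibitem{muh-sol} P. S. Muhly and B. Solel, Subalgebras of groupoid
$C^*$-algebras, J. Reine Angew. Math. 402 (1989), 41--75.

\bibitem{oai} OpenAI, Vanishing of higher bounded Hochschild cohomology,
preprint, September 2026, github.com/openai/math.

\bibitem{pat} A. L. T. Paterson, Virtual diagonals and $n$-amenability for Banach
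algebras, Pacific J. Math. 175 (1996), 161--185.

\bibitem{pat-smi} A. L. T. Paterson and R. R. Smith, Higher-dimensional virtual
diagonals and ideal cohomology for triangular algebras, Trans. Amer. Math. Soc.
349 (1997), 1919--1943.

\bibitem{pow-book} S. C. Power, {\em Limit Algebras}, Pitman Research Notes in
Mathematics 278, Longman, 1992.

\bibitem{pow2} S. C. Power, Homology for operator algebras II: stable homology
for non-self-adjoint algebras, arXiv:funct-an/9405005.

\bibitem{pow-sto} R. T. Powers and E. St\o rmer, Free states of the canonical
anticommutation relations, Comm. Math. Phys. 16 (1970), 1--33.

\bibitem{she} M. V. Sheinberg, On the relative homological dimension of group
algebras of locally compact groups, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem{sin-smi} A. M. Sinclair and R. R. Smith, {\em Hochschild Cohomology of
von Neumann Algebras}, Cambridge University Press, 1995.

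\bibitem{tak} M. Takesaki, Duality for crossed products and the structure of von
Neumann algebras of type III, Acta Math. 131 (1973), 249--310.

\end{thebibliography}

\end{document}
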